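# A Single-Exponential Meta Theorem for Disjoint-Paths Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Disjoint-paths logic, FO+dp, is first-order logic with predicates for vertex-disjoint paths between given pairs of vertices. Let $\varphi$ be a sentence of this logic and $h$ an integer. We prove that, in an arbitrary $n$-vertex graph, a set of $k$ vertices whose deletion leaves a $K_h$-minor-free graph satisfying $\varphi$ can be found in randomized time $2^{O(k)}n^{O(1)}$. The property need not be hereditary, and vertices may carry colors and weights. Earlier meta theorems for this logic give no useful bound on the dependence on $k$. Ours is optimal under the Exponential Time Hypothesis.

## 1 Introduction

An algorithmic meta theorem turns the logical definition of a problem into an algorithm for it. Courcelle's theorem [4] does this for monadic second-order logic on graphs of bounded treewidth. A central logic beyond bounded treewidth is *disjoint-paths logic* FO+dp [31], which expresses connectivity, minor containment and topological minor containment. Golovach, Stamoulis and Thilikos [13] proved that its model checking problem is fixed-parameter tractable on classes excluding a minor. Schirrmacher, Siebertz, Stamoulis, Thilikos and Vigny [30] extended this to classes excluding a topological minor. Similar results hold for several related logics [8, 22, 26, 29].

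The typical application is a deletion problem: remove $k$ vertices so that the rest has a fixed property. One writes a sentence with $k$ extra quantifiers and obtains time $f(k)n^{O(1)}$, with no useful bound on $f$. This is, for instance, how [30] treats the hitting of topological minors, first shown to be fixed-parameter tractable in [11].

Good bounds have come from other methods. When the remaining graph must have bounded treewidth, protrusion techniques give time $2^{O(k)}n^{O(1)}$ [10, 20]. Beyond that, the best published dependence is $2^{O(k\log k)}$ for deletion to planar graphs [17] and $2^{O(k^{16})}$ for deletion to a general minor-closed class [14], improving [27]. It is natural to ask whether the generality of the logic must be paid for in the dependence on $k$.

**Our results.** We show that it need not be, provided that the remaining graph excludes a minor.

> **Theorem 1.1.** For every integer $h$ and every FO+dp sentence $\varphi$ there is a randomized algorithm with the following specification. The input is a colored $n$-vertex graph $G$ with nonnegative integer vertex weights, a set $U$ of undeletable vertices, and an integer $k<n$. A *solution* is a set $S\subseteq V(G)\setminus U$ of size $k$ such that $G-S$ is $K_h$-minor-free and satisfies $\varphi$. The algorithm runs in time $2^{O(k)}n^{O(1)}$ and outputs only solutions. If a solution exists, it outputs one of minimum weight with probability at least $1/2$.

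The hidden constants depend on $h$ and $\varphi$, and we count arithmetic on weights at unit cost. The theorem includes Vertex Cover, so the dependence on $k$ cannot be improved to $2^{o(k)}$ under the randomized Exponential Time Hypothesis.

On arbitrary input graphs, the theorem applies to every definable property of minor-free graphs. Examples are being planar and 3-connected, being 4-regular and of genus at most $g$, and belonging to a proper minor-closed class.

On a class excluding a minor, it applies to every definable property. Examples are excluding a finite family of topological minors, and having all red vertices in one component and all blue vertices in another. Edge deletion is covered by subdividing the edges. Selection problems are covered as well.

> **Corollary 1.2.** Let $\varphi(S)$ be an FO+dp formula with a free set variable. On every class excluding a minor, a minimum-weight set $S$ of size $k$ satisfying $\varphi$ can be found in randomized time $2^{O(k)}n^{O(1)}$.

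To see this, attach a colored pendant vertex to each vertex, make only these deletable, and read "$v\in S$" as "$v$ has lost its pendant vertex".

Unlike [30], we need an excluded minor rather than an excluded topological minor. We also make no attempt to optimize the polynomial factor.

**Our techniques.** We start from a set $X$ of at most $k+1$ vertices such that $G-X$ is minor-free, and combine three ideas.

1. *Few types.* A minor-free graph with $b$ boundary vertices has an equivalent graph with $O(b)$ vertices. If the boundary lies on few curves of the near-embedding, only $2^{O(b)}$ such graphs occur.
2. *Cutting rings.* A ring of constant width that the solution avoids can be thinned out, without affecting any solution that avoids it, until it has a small cut. With the first idea, this handles any part of the graph that has few neighbors in $X$.
3. *Linear total cost.* We cut $G-X$ into such parts with $O(k)$ guessed bits in total. Here the rings cannot avoid the solution. Around each solution vertex in a ring we grow a region until it is bounded by clean rings. The boundary of this region is no longer, up to a constant factor, than the number of solution vertices in it. We can therefore afford to guess its type, and we never pay for those vertices again.

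Several ingredients adapt earlier ideas. Annotations and the scheme of Lemma 3.1 come from [13]; we give a proof because we need all contexts at once. Lemma 3.2 follows the argument of Baste, Sau and Thilikos [3] for minors. The counting is in the spirit of Catalan structures [6]. Our separators combine layering [2, 7] with the argument of Lipton and Tarjan [21]. Guessing the few solution vertices in a well-chosen layer is familiar from subexponential algorithms [9].

**Organization.** Section 2 collects the tools we cite. Section 3 constructs representatives of linear size. Section 4 sets up the geometry and shows how to cut rings. Section 5 treats parts with few neighbors in $X$, and Section 6 proves Theorem 1.1.

## 2 Preliminaries

We fix $h$ and $\varphi$, and assume that the parameter bound $k$ is at least 2 in asymptotic estimates.

### 2.1 Graphs

For a vertex set $D$, we write $N(D)$ for its set of neighbors outside $D$.

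**Lemma 2.1.** *There is a constant $\eta$ such that the following holds in every $K_h$-minor-free graph. Let $D_1,\dots,D_m$ be disjoint connected sets that avoid a set $Q$.*

*(a) We have $\sum_i|N(D_i)\cap Q|\le\eta(m+|Q|)/2$. In particular, if every $D_i$ has at least $\eta$ neighbors in $Q$, then $m\le|Q|$ and the sum is at most $\eta|Q|$.*

*(b) The sets $N(D_i)\cap Q$ take $O(|Q|+1)$ different values.*

Both parts follow by contracting the sets $D_i$, since minor-free graphs have linearly many edges and linear neighborhood complexity [12].

**Lemma 2.2.** *Consider a family of subgraphs, each with a subtree of a tree $T$ as its* support*, such that members with disjoint supports are disjoint. Let $\nu$ be the maximum number of disjoint members. There is a set $F$ of at most $2\nu$ vertices of $T$, called a* frame*, that meets every support and such that each component of $T-F$ has at most two neighbors in $F$. Moreover, $F$ has a subset $F'$ with $|F'|\le2$ such that no component of $T-F'$ contains the supports of more than $\nu/2$ disjoint members.*

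*Proof.* Root $T$. Repeatedly select a deepest vertex whose subtree contains a support that is not yet met. These supports are disjoint, so at most $\nu$ vertices are selected. Close the selection under lowest common ancestors to obtain $F$.

Two disjoint subtrees cannot both carry more than $\nu/2$ disjoint members. Hence some vertex $z$ is such that no component of $T-z$ does. If $z\in F$, take $F'=\{z\}$. Otherwise take the neighbors of the component of $T-F$ containing $z$. ∎

Our families consist of the connected subgraphs that have many neighbors in a given set. For these, $F$ is computed in polynomial time by inspecting components.

**Theorem 2.3** (Structure theorem, in the form of [5, Theorem 4]; for algorithms see [15, 16]). *There is a constant $\alpha$ such that every $K_h$-minor-free graph has a rooted tree decomposition, computable in polynomial time, with the following properties at each index $t$.*

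- *The torso consists of a set $A_t$ of at most $\alpha$ apices, a graph drawn in a surface of Euler genus at most $\alpha$, and at most $\alpha$ vortices of width at most $\alpha$.*
- *The adhesion set to the parent is contained in $A_t$.*
- *The adhesion set to a child, without $A_t$, lies in a bag of a vortex or in a vertex, edge or facial triangle of the drawn graph.*

By the usual normalization, we assume that the part strictly below each child is connected and adjacent to its whole adhesion set. The drawing may then contain extra edges.

Graphs whose torsos are almost embeddable with these bounds exclude some clique $K_{h^+}$ as a minor [18]. We take $h^+\ge h$ and put $h':=h^++\eta$.

### 2.2 Logic and boundaried graphs

The atom $\mathrm{dp}_r[(x_1,y_1),\dots,(x_r,y_r)]$ holds if there are vertex-disjoint paths joining $x_i$ to $y_i$ for all $i$. Trivial paths are allowed. We assume that $\varphi$ is in prenex form with variables $x_1,\dots,x_q$, and that its atoms have at most $q$ pairs.

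An *annotated graph* is a colored graph with vertex sets $V_1,\dots,V_q$. The variable $x_i$ ranges over $V_i$, while paths may use all vertices. The input graph has $V_i=V(G)$. An annotated graph is *good* if it is $K_h$-minor-free and satisfies $\varphi$.

Let $G$ be an annotated graph with a *boundary* $B\subseteq V(G)$. A *context* is an annotated graph $H$ with $V(H)\cap V(G)=B$ that agrees with $G$ on the colors and annotation of $B$. Two graphs that agree on a common boundary are *equivalent* if, for every context, their unions with it agree on $\varphi$ and have the same minors on at most $h'$ vertices. Equivalence is preserved by gluing and by shrinking the boundary.

These properties are definable in monadic second-order logic, so there are finitely many classes for each fixed $|B|$ [4]. For bounded $|B|$, we can therefore store representatives and distinguishing contexts, and find the representative of a given graph in polynomial time. Here $\varphi$ is evaluated by brute force, using the disjoint paths algorithm [24].

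### 2.3 Walls

The *inside* of a wall $W$ in $G-A$ is the component of $G-A-\mathrm{Per}(W)$ containing the center of $W$, where $\mathrm{Per}(W)$ is the perimeter. We call $W$ *$A$-flat* if it avoids $A$ and the inside of each subwall $W'$ meets $W$ only in $W'$. Disjoint subwalls then have disjoint insides, and each layer of $W$ separates the inner layers from the outer ones in $G-A$. This notion is weaker than the usual flatness.

**Proposition 2.4** ([19], [28, Theorem 8]). *Given a $K_{h'}$-minor-free graph $G$ and an integer $r$, in time $2^{O(r^2)}|G|^{O(1)}$ one can find either a tree decomposition of width $O(r)$, or a set $A$ of size $O(1)$ and an $A$-flat wall of height at least $r$.*

A vertex $u\notin B$ is *irrelevant* for $(G,B)$ if the following holds for every graph $H$ that meets $G$ only in $B$. Deleting $u$ from $G\cup H$ changes neither the minors on at most $h'$ vertices nor the dp-atoms with at most $q$ pairs from $B\cup V(H)$. By monotonicity, deleting edges at $u$ is then harmless too.

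**Proposition 2.5** ([24, Section 10], [25]; see also [3, Section 5]). *For all $a$ and $r$ there is $r'$ such that the following holds. Let $G$ be $K_{h'}$-minor-free and let $B$ be the vertex set of at most $a$ paths of $G$. In any wall of height $r'$ in $G-B$, one can find in polynomial time a subwall of height $r$ whose vertices are all irrelevant for $(G,B)$.*

The cited theorems assume a flat wall whose compass avoids $B$, and such a wall exists here. The flat wall theorem gives a bounded set $A$ and many disjoint flat subwalls in $G-A$. Each of the at most $a+|A|$ paths covering $B\setminus A$ meets the compass of at most one of them.

We also use a standard consequence of the grid theorem. If each of many disjoint paths meets each of many other disjoint paths or cycles, then their union contains a large wall.

## 3 Representatives of linear size

We first extend Proposition 2.5 to annotated graphs.

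**Lemma 3.1.** *For every $a$ there is $r_0$ such that the following holds. Let $G$ be an annotated $K_{h'}$-minor-free graph, let $|A|\le a$, and let $W$ be an $A$-flat wall of height $r_0$ with inside $I$. In polynomial time we can remove some vertices of $I$ from the annotation and find a subwall $W'$ of height 5 in $I$ with this property. If $G'$ arises from the re-annotated graph by deleting a vertex of $W'$, or some edges at one such vertex, then for every $A'\subseteq A$ the graphs $G-A'$ and $G'-A'$ are equivalent with boundary $V(G)\setminus(I\cup A')$.*

*Proof.* Let $I=I_0\supseteq I_1\supseteq\cdots$ be the insides of central subwalls, with $\rho_0$ layers between consecutive perimeters, for a large constant $\rho_0$. An *extension* is the union of some $G-A'$ with a context. An *assignment* maps some of the variables to vertices. All equivalence relations below relate only assignments with the same domain. They are computable in polynomial time, and their index is bounded independently of $r_0$.

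**Claim 1.** *For each $\ell$ there is an equivalence relation on assignments into $I_{\ell+1}$ with the following property. If $\bar v$ and $\bar v'$ are equivalent and $\bar u$ assigns the other variables outside $I_\ell$, then $\bar u\bar v$ and $\bar u\bar v'$ satisfy the same atoms in every extension.*

Let $C$ and $C'$ be the perimeters bounding $I_\ell$ and $I_{\ell+1}$. Fix $A'$. Let $G_0$ be the subgraph of $G-A'$ induced by $(I_\ell\setminus I_{\ell+1})\cup C\cup A$, with boundary $C\cup C'\cup(A\setminus A')$.

Suppose that $G_0-A$ has $\rho_0$ disjoint $C$–$C'$ paths. They meet all $\rho_0$ layers in between, so together with these layers they contain a large wall that avoids the boundary. Proposition 2.5 gives an irrelevant vertex of degree three in this wall. One of its edges lies on none of the layers. Delete this edge, for the purposes of this claim only, and repeat.

In the end, a set $Q$ of fewer than $\rho_0$ vertices separates $C$ from $C'$ in $G_0-A$. No atom of $\varphi$ with arguments outside $I_\ell\setminus I_{\ell+1}$ has changed. Classify $\bar v$ by its colors, its equalities, its adjacencies within itself and to $A$, and, for each $A'$, the dp-atoms on $\bar v\cup Q\cup A$ that hold on the inner side of $Q\cup A$. This proves Claim 1.

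Let $\varphi_i$ be $\varphi$ without its first $i$ quantifiers.

**Claim 2.** *If $m-\ell\ge2^{q-i}$, there is an equivalence relation $\sim_{i,\ell,m}$ on assignments of some of $x_1,\dots,x_i$ into $I_m$ with the following property. If $\bar v\sim_{i,\ell,m}\bar v'$ and $\bar u$ assigns the rest of $x_1,\dots,x_i$ outside $I_\ell$, then $\varphi_i(\bar u\bar v)\Leftrightarrow\varphi_i(\bar u\bar v')$ in every extension.*

For $i=q$ this follows from Claim 1. For $i<q$, let $c=\lfloor(\ell+m)/2\rfloor$. Declare $\bar v$ and $\bar v'$ equivalent if $\bar v\sim_{i+1,c,m}\bar v'$ and if the assignments $\bar vw$ and $\bar v'w$, with $w\in V_{i+1}\cap I_c$, realize the same classes of $\sim_{i+1,\ell,c}$. A value of $x_{i+1}$ outside $I_c$ is then matched by itself, and a value in $I_c$ by one that realizes the same class. This proves Claim 2.

We now replace each $V_i$ in turn by $(V_i\setminus I_{m_i})\cup Q_i$, where $m_0=0$, and $m_i$ and $|Q_i|$ are bounded. Choose $m_i\ge m_{i-1}+2^q$ such that $I_{m_i-2^q}\setminus I_{m_i}$ avoids $Q_1\cup\dots\cup Q_{i-1}$. Every assignment of $x_1,\dots,x_{i-1}$ from the new sets splits into a part outside $I_{m_i-2^q}$ and a part $\bar v$ in $I_{m_i}\cap(Q_1\cup\dots\cup Q_{i-1})$.

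There are boundedly many such $\bar v$. For each of them, and each class of $\sim_{i,m_i-2^q,m_i}$ realized by some $\bar vw$ with $w\in V_i\cap I_{m_i}$, put one such $w$ into $Q_i$. By Claim 2, the replacement does not change the truth of $\varphi$ in any extension.

Now $I_{m_q}$ contains boundedly many annotated vertices. For $r_0$ large, it contains a large subwall $W''$ whose inside $I''$ has none. Apply Proposition 2.5 to $G[I''\cup\mathrm{Per}(W'')\cup A]-A'$, with everything outside $I''$ as boundary. Do this for each $A'\subseteq A$ in turn, on smaller and smaller subwalls. The last subwall is $W'$. ∎

**Lemma 3.2.** *Given an annotated $K_{h'}$-minor-free graph $G$ with boundary $B$, we can compute an equivalent graph with $O(|B|+1)$ vertices in time $2^{O(|B|)}|G|^{O(1)}$.*

*Proof.* Let $b=|B|$. If $b$ is below a large constant, use a stored representative. Otherwise apply Proposition 2.4 with $r=c\sqrt b$, for a large constant $c$. If it returns a flat wall, that wall has $b+1$ disjoint subwalls of height $r_0$, and the inside of one of them avoids $B$. Delete a vertex by Lemma 3.1 and repeat.

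Eventually we get a tree decomposition of width $O(\sqrt b)$, and hence a separation of order $O(\sqrt b)$ that is balanced for $B$. Add the separator to the boundary, recurse on both sides, and glue the results. The two new boundaries have size at most $2b/3+O(\sqrt b)$ each and $b+O(\sqrt b)$ together. This standard recurrence gives total size $O(b+1)$. ∎

We call the output of Lemma 3.2 a *reduced* graph.

## 4 Charts and rings

From now on $X$ is a vertex set such that $G':=G-X$ is $K_h$-minor-free, and we fix a decomposition of $G'$ from Theorem 2.3.

### 4.1 Charts

The *chart* of an index $t$ describes the whole graph $G'-A_t$. Its *nodes* are the vertices of the drawn graph. A *bridge* is either a drawn edge of $G'$, or the part strictly below a child attached to the drawn graph, together with its edges to nodes. Bridges with the same set of one, two or three nodes form a *cell*. All other vertices of $G'-A_t$ are *remote*. They are adjacent only to each other and to nodes on vortices.

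Let $\Gamma$ be the incidence graph of nodes and cells, drawn in the surface. Add dummy cells between consecutive nodes of each vortex. Then add further dummy cells, without splitting any face, until $\Gamma$ is connected and all faces are discs. The *root faces* are those containing vortices, or one arbitrary face if there is no vortex.

Let $M$ be the incidence graph of nodes and faces, drawn in the same surface. Its faces correspond to the cells. Take a breadth-first forest of $M$ from the root faces. A node at distance $2i+1$ from them has *depth* $i$.

The *spine* of a node consists of the nodes on its forest path to a root face. We also view it as a curve that meets $\Gamma$ only in these nodes. A *vertical path* is a subpath of a spine of some chart, or a single vertex of $G'$.

Call two nodes *close* if they lie on a common face. Nodes of the same cell are close. The *layer tree* $\Lambda$ has, at depth $i$, the components of the closeness graph on the nodes of depth at least $i$, ordered by inclusion. Define $\pi\colon V(G')\setminus A_t\to V(\Lambda)$ as follows.

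- A node of depth $i$ is mapped to its component at depth $i$.
- A vertex inside a bridge is mapped like a shallowest node of its cell.
- A remote vertex is mapped to the root.

Adjacent vertices have equal or adjacent images, and a spine is mapped onto a path from the root. For a set $\mathcal P$ of spines, let $\Lambda_{\mathcal P}$ be the subtree formed by the root and their images. Let $d_{\mathcal P}(v)$ be the depth of the deepest ancestor of $\pi(v)$ in $\Lambda_{\mathcal P}$. This function changes by at most one along an edge, and on the spines in $\mathcal P$ it equals the depth. For a single spine $P$ we write $d_P$.

**Tree decompositions.** We use the construction of [7]. The edges of $M$ outside the forest contain a spanning tree of the dual of $M$, and by Euler's formula only $O(1)$ edges are left over. Use this dual tree as the decomposition tree. The bag of a cell consists of the nodes on the forest paths from its at most six corners and from the ends of the leftover edges. Whenever a bag contains a node of a vortex, add the vortex bag of that node.

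This gives a tree decomposition $\mathcal T_t$ of the torso without $A_t$. Each bag consists of $O(1)$ spines and $O(1)$ further vertices. Adding $A_t$ to all its bags and joining these trees gives a tree decomposition $\mathcal T$ of $G'$ with bags of the same form.

**Lemma 4.1.** *Let $E\subseteq V(G')$, and let $B$ be disjoint from $E$ with $|B\cap X|<\eta$. Suppose that $B\setminus X$ is covered by $m$ vertical paths that avoid $E$. Up to isomorphisms fixing $B$, at most $2^{O(|B|+1)}m!$ reduced graphs with boundary $B$ are equivalent to an annotated subgraph of $G[E\cup B]$.*

*Proof.* Let $G^+$ arise from $G'$ by joining consecutive nodes on all spines. In each face the new edges form a star, so the torsos stay almost embeddable and $G^+$ is $K_{h^+}$-minor-free. A vertex is a node of at most one chart, so the new edges form a forest. We may therefore assume that the $m$ paths are disjoint, and that $m\le|B|$.

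On each path, join consecutive vertices of $B$ by an edge. Adding these edges to $G[E\cup B]-X$ gives a minor of $G^+$. Hence adding them to any subgraph of $G[E\cup B]$ gives a $K_{h'}$-minor-free graph. They form a context, so the same holds for every equivalent graph.

There are $2^{O(N)}$ unlabeled $K_{h'}$-minor-free graphs on $N=O(|B|+1)$ vertices [1]. There are $2^{O(N)}$ ways to specify the colors, the annotation, the boundary, and which edges are original or added. The boundary is then labeled by naming and orienting at most $m+\eta$ paths. ∎

### 4.2 Cutting a ring

Let $\rho$ be a large constant. A *window* is an interval $[j,j+\rho)$. A *ring* in a chart is given by a vertex $x$ of $\Lambda$ at depth $j$ and a set $\mathcal K$ of descendants of $x$ at depth $j+\rho$.

A vertex $v$ is *above* the ring if $\pi(v)$ is not in the subtree of $x$. It is *below* the ring if $\pi(v)$ is in the subtree of a member of $\mathcal K$. The other vertices of $G'-A_t$ form the ring. A connected subgraph of $G'-A_t$ *crosses* the ring if it has vertices both above and below it. For example, the vertices whose value $d_P$ lies in a given window form a ring with $|\mathcal K|\le1$.

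An edge $uc$ of $\Gamma$ is *horizontal* if the cell $c$ has another node of the same depth as $u$. To *unlink* $uc$ is to delete all edges at $u$ in the bridges of $c$. Our algorithms work on a graph $G^*$ that arises from $G$ by shrinking the annotation and by unlinking non-horizontal edges that lie on cycles of the current graph $\Gamma$.

After an unlinking, each bridge of $c$ remains attached to the other nodes of $c$. In any other chart, the deleted edges are incident with an apex or a remote vertex, or they lie inside a bridge that contains the cycle. So bridges always remain connected and attached to all current neighbors of their cell.

Neighborhoods now refer to $G^*$. A connected subgraph of $G^*-X$ is *rich* if it has at least $\eta$ neighbors in $X$. Let $\nu(D)$ be the maximum number of disjoint rich subgraphs of $G^*[D]$.

**Lemma 4.2.** *Let $D\subseteq V(G')\setminus A_t$, and let $R$ be a ring of chart $t$. Put $\kappa=|\mathcal K|$ and $b=|N(D)\cap R|$.*

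*(a) At most $O(\kappa(\kappa+b))$ components of $G^*[D]$ cross $R$.*

*(b) In polynomial time we can modify $G^*$ inside $D\cap R$ and find a set of $O(\kappa(\kappa+b+\nu(D\cap R)))$ vertices that meets every crossing path whose edges all have an end in $D$. For every $E\supseteq D$ and every $T$ disjoint from $D\cap R$, the modification preserves the equivalence class of $G^*[E\cup N(E)]-T$ with boundary $N(E)\setminus T$.*

*Proof.* Suppose we are given $N$ disjoint crossing paths. Shorten each to a *rail*. A rail starts at a node of depth $j+1$ under $x$ and ends at a node below the ring. Its other nodes lie in the ring at depth at least $j+2$. A cell has at most three nodes, so the rails give disjoint paths in $\Gamma$.

Keep $\Omega(N/\kappa)$ rails that end in the same $K\in\mathcal K$ and whose first nodes have spines ending in the same root face. Contract the union of these spines to a point $o$. Contract a tree of $M$ that spans the nodes of $K$ to a point $o'$. The rails become internally disjoint curves from $o$ to $o'$.

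By Euler's formula, all but $O(1)$ of the regions between them are discs bounded by two rails. Discard the other regions. Also discard regions that contain a root of the forest or another member of $\mathcal K$. Each such member lies in a single region, because it is connected through faces and avoids the rails. From the remaining regions we form $\Omega(N/\kappa)-O(\kappa)$ closed discs $\Delta$, each made of $\rho$ consecutive regions, which are disjoint except for $o$ and $o'$.

For $j+3\le i\le j+\rho$, let $K_i$ be the ancestor of $K$ at depth $i$, and let $\Omega_i$ be the union of the original faces incident with a node of $K_i$. The boundary of $\Omega_i$ is a subgraph of the original graph $\Gamma$ that separates $o$ from $o'$.

Each node of this boundary lies on a face incident with $K_i$ and on a face that is not, so it has depth $i-1$. Each of its cells is incident with two of its edges. Hence its edges are horizontal and still present, and the boundaries for different $i$ are disjoint. No dummy cell lies on it, since a dummy cell has nodes of depth $0$ or the same face on both sides.

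In each disc $\Delta$, every such boundary contains a path between the two outer rails, and this path meets all rails of $\Delta$. It lifts through bridges to a path of $G^*$ in $R$.

For (a), take one crossing path from each crossing component. The lifted path in a disc $\Delta$ joins two different components, so it contains a vertex of $N(D)\cap R$. There are therefore at most $b$ discs, and (a) follows.

For (b), take a maximum family of disjoint paths as in the statement, and discard the at most $b$ paths that meet $N(D)\cap R$. If $\rho$ is large, the rails and boundary paths in each $\Delta$ contain a large wall. It has a subwall $W$ of height $r_0$ whose perimeter bounds a disc $\Delta_W\subseteq\Delta$ containing $W$. Here $r_0$ is the constant of Lemma 3.1 for $a=\alpha+\eta$.

Everything in $\Delta_W$ belongs to $R$. Indeed, no node in it is below the ring, by the choice of $\Delta$. The spine of each of its nodes leaves $\Delta_W$ through a node of the perimeter, so these nodes lie strictly under $x$.

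Replace each cell of $W$ by a path or a tripod in one of its bridges. This gives a wall of $G^*$. It is $(A_t\cup X)$-flat, because a cell on a cycle has at most one further node. Its inside consists of nodes of $\Delta_W$ and vertices of cells in $\Delta_W$.

The wall together with its inside is connected, lies in $R$, and meets $D$. These sets are disjoint for different discs. If there are more than $b+\nu(D\cap R)$ discs, one of the sets avoids $N(D)$ and is not rich. It then lies in $D\cap R$, and it has at most $\alpha+\eta$ neighbors in $A_t\cup X$. Apply Lemma 3.1 to this set together with those neighbors.

The resulting subwall $W'$ has a node off its perimeter. The spine of this node meets the perimeter of $W'$ at a smaller depth. So $W'$ has two consecutive nodes of different depths, and one of the two edges of $\Gamma$ between them is not horizontal. Unlink it. Lemma 3.1 gives the required equivalence, whichever apices lie in $T$.

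Repeat this as long as a suitable wall is found. At the end, the number of disjoint paths is within the stated bound, and Menger's theorem gives the cut. ∎

## 5 Computing representative families

This section treats parts that have few neighbors in $X$.

**Lemma 5.1.** *Let $E\subseteq V(G')$ have fewer than $\eta$ neighbors in $X$, with $|N(E)|=O(k)$. Let $Y$ be disjoint from $E$, and put $B=N(E)\setminus Y$. Suppose that $B\setminus X$ is covered by $m$ vertical paths that avoid $E$, where $m\log(m+1)=O(k)$. Let a set $U$, vertex costs, and an integer $s\le k$ be given.*

*In randomized time $2^{O(k)}n^{O(1)}$ we can compute a family of at most $2^{O(|B|+1)}m!$ subsets of $E\setminus U$ of size $s$ with the following property. For each fixed $S_0\subseteq E\setminus U$ of size $s$, with probability at least $1/2$ the family contains a set $S'$ of no greater cost such that $G^*[E\cup B]-S'$ and $G^*[E\cup B]-S_0$ are equivalent with boundary $B$.*

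*Proof.* We work on copies of $G^*$ and $U$. Let $p=C(k+|N(E)|)$ for a large constant $C$. We decompose $E$ recursively into *parts*, starting with $E$ itself. For a part $D$, let $\widehat D$ be the graph on $D\cup(N(D)\cap E)$ formed by the edges with an end in $D$.

*Balanced separators.* Given weights on $\widehat D$, take a bag of $\mathcal T$ that is a balanced separator of $\widehat D$, say from chart $t$. We build a separator from the following vertices, as far as they belong to $\widehat D$. First take the $O(1)$ vertices of the bag that are not on its spines.

Then, for each spine $P$ of the bag, choose a weighted median $i$ of $d_P$. Take the vertices of $P$ whose depth is within $(p+1)\rho$ of $i$. On each side of $i$ on which $P$ continues beyond this range, the range contains $p$ disjoint windows. For at least half of them, the ring contains at most $2|N(D)|/p$ vertices of $N(D)$. Choose one of these rings $R$ uniformly at random, add $D\cap R$ to $U$, and apply Lemma 4.2(b) to $D\setminus A_t$. Take the resulting cut, which has size $O(1+|N(D)|/p)$ because $E$ has no rich subgraph.

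After removing these vertices, every component of $\widehat D$ has at most half the weight. If it meets none of the spines, it avoids the bag. If it meets a spine $P$, the cuts keep it away from the value $i$ of $d_P$, so it lies on one side of the median.

*The recursion.* We build two such separators and let $\Sigma(D)$ be their union. The first is for the indicator function of $D$. The second gives weight $(3/2)^a$ to each $z\in N(D)\cap E$, where the *age* $a$ is the number of recursion steps since $z$ last belonged to a separator. The children of $D$ are the components of $G^*[D]-\Sigma(D)$. The recursion has depth at most $\log n+1$.

Let $\omega(D)$ be the total weight in the second weighting. Every child $D'$ satisfies
$$\omega(D')\le\tfrac34\,\omega(D)+|\Sigma(D)|,\qquad\text{where}\quad|\Sigma(D)|=O\bigl(p+|N(D)|/p\bigr).$$
For large $C$, induction gives $\omega(D)=O(p)$. Thus $|N(D)|=O(k)$, all cuts have size $O(1)$, and all ages are $O(\log k)$.

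Each separator is covered by $O(1)$ vertical paths that avoid all later parts. So the bag $(N(D)\cup\Sigma(D))\setminus Y$ has size $O(k)$. Outside $X$, it is covered by $m+O(\log k)$ vertical paths that avoid the children of $D$.

*Success probability.* While processing $D$, we add a vertex of $S_0$ to $U$ with probability $O(|S_0\cap D|/p)$. The parts at one depth are disjoint. For large $C$, the conditional probability of such a failure at any given depth is therefore at most $1/2$. So $S_0$ avoids the final set $U$ with probability $\Omega(1/n)$. By Lemma 4.2(b), the modifications preserve the equivalence class for every deletion set that avoids $U$.

*Dynamic programming.* Process the parts bottom-up, gluing in the children one at a time. A state records which vertices of the bag are deleted, how many vertices are deleted so far, and a reduced graph equivalent to what has been processed. We apply Lemma 3.2 after each step, compare states up to isomorphism [23], and keep a cheapest deletion set for each state.

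By Lemma 4.1, there are $2^{O(k)}(m+O(\log k))!=2^{O(k)}$ states at each step. At the root, the boundary is $B$, and there are at most $2^{O(|B|+1)}m!$ states of size $s$. If $S_0$ avoids $U$, induction shows that one of them is equivalent to $S_0$ and no more expensive.

Repeat the whole procedure $O(n)$ times, and keep a cheapest set for each reduced graph. The bound of Lemma 4.1 also applies to the merged family. ∎

## 6 The deletion algorithm

The main step is the following lemma.

**Lemma 6.1.** *Let $G$, $U$ and weights $w$ be as in Theorem 1.1. Let $X\subseteq U$ be such that $|X|\le k+1$ and $G-X$ is $K_h$-minor-free, and let $s\le k$. If a solution of size $s$ exists, then a randomized algorithm with running time $2^{O(k)}n^{O(1)}$ finds one of minimum weight with probability $2^{-O(k)}$.*

The algorithm makes random *guesses*. A guess that is right with probability $2^{-c}$ has *cost* $c$. Thus an entry of a list of length $z$, or a natural number $z$, can be guessed at cost $O(\log(z+2))$. We describe the run in which all guesses are right, and show that its total cost is $O(k)$. Other runs are stopped at the time limit, and every output is checked in $G$.

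### 6.1 Invariants and basic operations

We maintain the graph $G^*$, the growing set $U$, a set $Y$ of deleted vertices disjoint from $U$, and a set $Z\subseteq U\setminus X$ of separator vertices. Initially $Y=Z=\emptyset$. The vertices of $Y$ stay in $G^*$, so that the charts remain intact. The invariants are as follows.

1. For every $T$ disjoint from $U$, the graph $G^*-T$ is good if and only if $G-T$ is good.
2. There is a set $S$ disjoint from $U\cup Y$ such that $Y\cup S$ is an optimal solution. This set $S$ only shrinks during the run.

We apply Lemma 4.2(b) only when $D\cap R\subseteq U$, which preserves the first invariant. The *pieces* are the components of $G^*-(X\cup Y\cup Z)$. We use three operations.

- To *decide* a vertex outside $U\cup Y$, guess whether it is in $S$. If so, move it from $S$ to $Y$. Otherwise add it to $U$.
- To *expose* a vertex, decide it if necessary, and add it to $Z$ unless it is in $Y$.
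- To *resolve* a set $E$ with $N(E)\subseteq U\cup Y$, guess $|S\cap E|$ and apply Lemma 5.1. Guess a member $S'$ that is equivalent to $S\cap E$ and no more expensive. Add $S'$ to $Y$, add $E\setminus S'$ to $U$, and replace $S$ by $S\setminus E$.

Counting the failure probability of Lemma 5.1, resolving $E$ costs
$$O\bigl(1+|B|+m\log(m+1)+|S\cap E|\bigr).\tag{1}$$
We normally use the weights as vertex costs. When working on a ring $R$, we give $v$ the cost $(n+1)w(v)+1$ if $v\in R$, and $(n+1)w(v)$ otherwise. By optimality, $S'$ has the same weight as $S\cap E$. Hence
$$|S'\cap R|\le|S\cap E\cap R|.\tag{2}$$

For a union $D$ of pieces, put
$$\mu(D):=\nu(D)+|N(D)\setminus X|+|S\cap D|.$$
Initially $\nu(V(G'))=O(k)$. Indeed, in a family of disjoint rich subgraphs, at most $k$ meet $S$, and at most $|X|$ avoid it by Lemma 2.1(a) applied in $G-S$.

### 6.2 Cutting across a spine

**Lemma 6.2.** *Let $D$ be a union of pieces that avoids $A_t$, and let $\mu\ge\max\{2,\mu(D)\}$. Let $P$ be a spine of chart $t$, and let $\lceil\mu^{3/4}\rceil$ disjoint windows along $P$ be given. We can ensure, for one of the windows, that no rich piece in $D$ has values of $d_P$ on both sides of it. This changes only $D$ and exposes $O(\mu^{1/2})$ vertices. The cost is $O(\mu^{3/4})$, plus $O(1)$ for each vertex that leaves $S$.*

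*Proof.* Call a connected subgraph of $G^*[D]$ *wide* if it is rich or has at least $\eta$ neighbors in $Y\cup Z$. By Lemma 2.1(a), at most $\mu$ wide subgraphs are disjoint. Compute a frame $F$ in $\mathcal T_t$ for the wide subgraphs that meet a bag of $\mathcal T_t$. Let $\Phi$ be the union of the bags of $F$, and let $\mathcal P$ consist of $P$ and the spines of these bags. Then $|\mathcal P|=O(\mu)$.

Fix the components $C$ of $G^*[D\setminus\Phi]$ as vertex sets. The neighbors of each $C$ in $\Phi$ lie in at most two bags of $F$. Moreover, either $C$ is not wide, or it avoids all bags of $\mathcal T_t$, in which case $\pi$ is constant on it.

*Choosing the ring.* For a window $[j,j+\rho)$, let $x$ be the vertex of $\Lambda_P$ at depth $j$. Let $\mathcal K$ consist of its descendants in $\Lambda_{\mathcal P}$ at depth $j+\rho$. The resulting rings $R$ are disjoint for different windows. All members of $\mathcal K$ but one come from spines that leave $\Lambda_P$ within this window. By averaging, some window satisfies
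$$|\mathcal K|+|S\cap D\cap R|+|N(D)\cap R|+\nu(D\cap R)=O(\mu^{1/4}).$$
Guess this window and the number of vertices in $S\cap D\cap R$. We call these vertices *hits*.

Call a component $C$ *short* if $d_{\mathcal P}$ takes only values in $[j-\rho,j+2\rho)$ on it, and *long* otherwise. A long component that meets $R$ is not wide, and it crosses a ring of $\Lambda_{\mathcal P}$ for one of the two adjacent windows. There are $O(\mu)$ such rings. Each has $\kappa=O(\mu)$ and contains $O(\mu)$ vertices of $N(D)\cup\Phi$. By Lemma 4.2(a), only $\mu^{O(1)}$ long components meet $R$.

We treat each hit $v$ that is still in $S$ in one of two ways.

*Case 1: $v\in\Phi$, or $v$ lies in a short component $C$.* Guess at most two bags of $F$ that contain $v$, or $N(C)\cap\Phi$, respectively. Expose those of their vertices in $D$ that are not on their spines or have depth in $[j-\rho-1,j+2\rho]$. These are $O(1)$ vertices. Now either $v\in Y$, or the piece of $v$ is contained in $C$. In the latter case that piece is not rich or does not cross $R$.

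*Case 2: $v$ lies in a long component $C$.* Guess $C$ and the deepest ancestor of $\pi(v)$ in $\Lambda_{\mathcal P}$, at cost $O(\log\mu)$. Let $\mathcal Q\subseteq\mathcal P$ consist of the $O(1)$ spines of the at most two bags that contain $N(C)\cap\Phi$. The guess determines $d_{\mathcal Q}(v)$.

Divide the values of $d_{\mathcal Q}$ into the windows $[l\rho,(l+1)\rho)$. Call such a window *dirty* if, at the start of this lemma, it contained the value of a vertex of $S\cap C$. Guess the maximal run of dirty windows that contains $d_{\mathcal Q}(v)$, and let $g$ be its length. This costs $O(g)$.

Consider the at most two windows that border the run. Add the vertices of $C$ with values in them to $U$. These vertices are not in $S$. They are not in $Y$ either, since earlier steps in $C$ deleted vertices only in dirty windows.

Each bordering window gives $O(1)$ rings of $\Lambda_{\mathcal Q}$, with $\kappa=O(1)$. Since $C$ is not wide, each of them contains $O(1)$ vertices of $N(C)$, and $\nu(C)=0$. So Lemma 4.2(b), applied to $C$, gives a set $Q$ of $O(1)$ vertices that cuts $C$ across both windows.

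Let $E$ be the union of the components of $G^*[C]-(Q\cup Y)$ that meet the run. On $E$, the function $d_{\mathcal Q}$ stays within the run and its bordering windows. Hence $N(E)\setminus Y$ consists of $O(1)$ vertices and of vertices on $O(1)$ segments of spines in $\mathcal Q$, each of length $O(g)$. These segments avoid $C$.

Decide all vertices of $Q\cup N(E)$, and resolve $E$. Here $|B|=O(g)$ and $m=O(1)$, so by (1) the cost is $O(g+|S\cap E|)$. All vertices of $S\cap C$ in the run now leave $S$. There are at least $g$ of them, so they pay for this step. No vertex is added to $Z$.

*The cut.* Let $D'$ be the union of the rich pieces in $D$ that cross $R$. Now $S\cap D'\cap R=\emptyset$. We have exposed $O(1)$ vertices per hit. By (2), we have added to $Y$ no more vertices of $R$ than there were hits. Thus $|N(D')\cap R|=O(\mu^{1/4})$.

Add $D'\cap R$ to $U$ and apply Lemma 4.2(b) to $D'$. Expose the $O(\mu^{1/2})$ vertices of the cut that lie in $D'$. Now no rich piece in $D$ crosses $R$, which proves the statement. The cost not charged to $S$ is $O(\mu^{1/4}\log\mu+\mu^{1/2})$. ∎

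**Lemma 6.3.** *Let $D$ be a rich piece and $\mu=\mu(D)$. We can* split *$D$, that is, ensure that every piece $D'\subseteq D$ has $\nu(D')\le\nu(D)/2$. This changes only $D$ and exposes $O(\mu^{3/4})$ vertices. The cost is $O(\mu^{3/4})$, plus $O(1)$ for each vertex that leaves $S$.*

*Proof.* Guess $\mu$. Compute a frame in $\mathcal T$ for the rich subgraphs of $D$, and guess the at most two bags given by Lemma 2.2. Expose their vertices in $D$ that are not on their spines, including the apices.

Let $P$ be a spine of one of these bags. Apply Lemma 2.2 to the path formed by the values of $d_P$. The support of a rich subgraph of $D-A_t$ is its interval of values. Guess the at most two values that the lemma provides.

For each such value $i$, expose the vertices of $P\cap D$ whose depth is within $(p+1)\rho$ of $i$, where $p=O(\mu^{3/4})$ is large enough for Lemma 6.2. On each side of $i$ on which $P$ continues beyond this range, apply Lemma 6.2 to what remains of $D$, using $p$ windows in the range. There are $O(1)$ applications, and the parameter stays $O(\mu)$ throughout.

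Let $D'\subseteq D$ be a rich piece at the end. If it meets none of the spines, it avoids the chosen bags. If it meets a spine $P$, it does so outside the exposed ranges, so the cuts keep it away from the chosen values of $d_P$. In both cases Lemma 2.2 gives $\nu(D')\le\nu(D)/2$. ∎

### 6.3 The algorithm and its cost

*Proof of Lemma 6.1.* As long as there is a rich piece, split it. Then call a remaining piece *large* if it has at least $2\eta$ neighbors in $Z$. Resolve each large piece. Group the other pieces by their neighborhood in $X\cup Z$, and resolve each group. In these last steps we cover $B\setminus X$ by single vertices.

At the end, every vertex lies in $U\cup Y$. So $S=\emptyset$, and $Y$ is an optimal solution. It remains to bound the cost.

*The splits.* Let $\mathcal D_i$ be the set of pieces that are split while $2^i\le\nu<2^{i+1}$. Two split pieces are disjoint or nested. If they are nested, their values of $\nu$ differ by a factor of at least two. So the members of $\mathcal D_i$ are disjoint, and $|\mathcal D_i|=O(k/2^i)$.

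Their neighbors outside $X$ were removed when larger pieces were split, so these neighbors lie in no member of $\mathcal D_i$. With $Z$ denoting its final value, Lemma 2.1(a) gives
$$\sum_{D\in\mathcal D_i}\mu(D)=O(k+|Z|).$$
Apply Hölder's inequality and sum over $i$. For each fixed $0<\theta<1$ we get
$$\sum_{D\text{ split}}\mu(D)^\theta=O\bigl(k^{1-\theta}(k+|Z|)^\theta\bigr).\tag{3}$$
By Lemma 6.3, $|Z|$ is at most a constant times the left side for $\theta=3/4$. Hence $|Z|=O(k)$, and the right side of (3) is $O(k)$. At most $k$ vertices ever leave $S$, so all splits together cost $O(k)$.

*The groups.* At most $k$ pieces meet $S$. Lemma 2.1(b), applied in $G^*-(Y\cup S)$, shows that the others have $O(k)$ different neighborhoods in $X\cup Z$. Each group has $|B|<3\eta$. By (1), the groups cost $O(k)$ in total.

*The large pieces.* For a large piece $E$, let $b(E)=|N(E)\cap Z|$. By (1), it suffices to prove
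$$\sum_{E\text{ large}}b(E)\log b(E)=O(k).\tag{4}$$
Give each vertex of $Z$ the *rank* $\mu(D)$, where $D$ is the piece whose split exposed it. By (3) with $\theta=7/8$, the number of vertices of rank greater than $L$ is $O(kL^{-1/8})$.

All neighbors of $E$ in $Z$ were exposed by splits of pieces that contain $E$. Along this chain $\nu$ at least halves in every step, and $\nu\le\mu$. So at most $\log L+1$ of these splits have $\mu\le L$. For $L\ge1$, they expose at most $cL$ vertices together, where $c\ge1$ is a constant.

Consider the large pieces with $2^l\le b(E)<2^{l+1}$, and take $L=2^l/(2c)$. At least half of the neighbors of each such piece in $Z$ have rank greater than $L$, and this half has size at least $\eta$. By Lemma 2.1(a), the sum of $b(E)$ over these pieces is $O(k2^{-l/8})$. Multiplying by $l+1$ and summing over $l$ gives (4).

Equation (4) also verifies the hypothesis on $m$ in Lemma 5.1. The total cost is therefore $O(k)$. The run makes $O(k)$ calls to Lemma 5.1, and everything else takes polynomial time. ∎

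### 6.4 Proof of Theorem 1.1

We first find a set $X$ of at most $k$ vertices such that $G-X$ is $K_h$-minor-free, by iterative compression [32]. Add the vertices of $G$ one at a time. The previous set together with the new vertex is such a set of size at most $k+1$. Try all ways of deleting part of it and declaring the rest undeletable. Apply Lemma 6.1 with a valid sentence and all admissible sizes $s$.

Repeating each call $2^{O(k)}\log n$ times makes the total error probability at most $1/4$. If the instance has a solution, then a suitable set $X$ exists at every step.

Next, try all possibilities for the intersection of an optimal solution with $X$. Delete this intersection and add the rest of $X$ to $U$. Apply Lemma 6.1 with the sentence $\varphi$, repeating $2^{O(k)}$ times. Return the lightest solution found. ∎

## 7 Conclusion

For properties of minor-free graphs, the expressive power of disjoint-paths logic affects only the constants in the running time $2^{O(k)}n^{O(1)}$.

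The main remaining question is whether Theorem 1.1 extends to an excluded topological minor, the full range of [30]. Our proof does not cover this case. Bounded-degree expanders have no charts, and Lemma 4.1 has no direct analogue for them.

Two further questions seem natural. The guesses of Section 6 can be enumerated, so randomness is essential only in Lemma 5.1, and it would be interesting to remove it. Also, the logic enters only through Lemma 3.1 and the finite index of equivalence. One may therefore ask whether the same bound holds for the fragments of monadic second-order logic studied in [26, 29].
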